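\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{\Alph{lemma}}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\T{\mathbb T}

\begin{document}
\setcounter{section}{-1}
\title{Large values, exponential sums and\\ Bourgain's mean value theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of Bourgain's twelfth moment estimate for the first spacing problem of the Bombieri--Iwaniec method, the estimate behind the bound $\zeta(\frac12+it)\ll t^{13/84+\ve}$. The proof uses no decoupling theorem. It gives a sharp weak-type inequality, and so replaces the factor $N^\ve$ in the mean value by $\log N$.
\end{abstract}

\section{Introduction}

Write $e(y)=e^{2\pi iy}$ and, for $N\ge2$,
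\begin{equation}
A_r(N)=\int_0^1\!\!\int_0^1\!\!\int_{-1}^1\!\int_{-1}^1
\Big|\sum_{1\le n\le N}e\big(nx_1+n^2x_2+N^{\frac12}n^{\frac32}x_3+N^{\frac12}n^{\frac12}x_4\big)\Big|^{2r}dx_4\,dx_3\,dx_2\,dx_1 .
\end{equation}
We prove that
\begin{equation}\label{main}
A_6(N)\ll N^6\log N
\end{equation}
(Theorem 2). This contains the bound $A_6(N)\ll N^{6+\ve}$, which is the main result of Bourgain's paper \cite[Theorem 2]{B}.

These integrals come from the method of Bombieri and Iwaniec \cite{B-I1}, described in Huxley's book \cite{H}. There a long exponential sum is cut into pieces, and Poisson summation turns each piece into a sum with frequencies $(n,n^2,n^{3/2},n^{1/2})$. The double large sieve then leads to two counting problems, the first of which is to bound $A_r$. The case $r=4$ was settled in \cite{B-I2} and the case $r=5$ in \cite{H-K}.

Bourgain's treatment of $r=6$ starts from the decoupling theorem for the parabola \cite{B-D}. A bootstrap converts it into a bilinear decoupling inequality for curves in $\R^4$, and two more decouplings on larger domains follow. Demeter \cite[\S3]{D} shortened the argument by merging the last two. Both proofs depend on decoupling for the parabola, which has an iteration of its own (see also \cite{L}). More recently Glidewell \cite{G} proved a family of estimates for the curve $(t,t^2,t^3,t^4)$ that includes the analogue of Bourgain's. He uses the high-low method of Guth, Maldague and Wang \cite{G-M-W}, as developed in \cite{G-M} and \cite{M-O}. His proof involves a stopping time over many scales, pruning of wave packets, and decoupling theorems for the cone and the moment curve.

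The argument below is also of high-low type, and \cite{G} is its closest relative. In outline it runs as follows. Suppose that the sums over four separated intervals all exceed $\alpha$ at some point. Average their squares over a ball of radius $K$, in suitable coordinates, where $K$ is a small multiple of $\alpha^2/N$. Each of the four averages is then dominated by its off-diagonal part $G_j$. The elementary four-linear restriction inequality bounds the measure of the set of such points by
\begin{equation}\label{outline}
\alpha^{-8}\int|G_1G_2G_3G_4| .
\end{equation}
Each $G_j$ has $O(N^2/K)$ terms, and the terms of the product $G_1G_2$ turn out to be \emph{orthogonal}, as do those of $G_3G_4$. Hence \eqref{outline} is $O(\alpha^{-8}N^4K^{-2})=O(N^6\alpha^{-12})$.

The use of four-linear restriction on $K$-balls, and the critical relation $\alpha^2\approx KN$, are already in \cite[\S2]{G}, which follows \cite{G-M} and \cite{M-O}. Our contribution is to show that one scale $K$ suffices for each $\alpha$, and that once the diagonal is removed, a spacing lemma (Lemma B) replaces all the decoupling. The only recursion left is the passage from separated intervals to the full sum. For this we use the device of Bourgain and Guth \cite{B-G}, as \cite{B} does.

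The estimate for four intervals is Theorem 1 in \S1, and \eqref{main} is deduced in \S2. These two sections use nothing beyond Plancherel's theorem, Newton's identities and the residue theorem. In \S3 we indicate where the result enters the bound for $\zeta(\frac12+it)$, and \S4 treats sharpness and the other moments.

\section{A large values inequality}

Fix $N\ge2$ and complex numbers $a_n$ with $|a_n|\le1$. Let $\T=\R/\mathbb Z$ and put
$$
\Phi(v)=\big(v,\ v^2,\ N^{\frac12}v^{\frac32},\ N^{\frac12}v^{\frac12}\big),\qquad
\Omega=\T^2\times[-1,1]^2 .
$$
For an interval $I\subset(0,N]$ and $x\in\T^2\times\R^2$, let
$$
S_I(x)=\sum_{n\in I}a_n\,e\big(x\cdot\Phi(n)\big).
$$
The measure of a set $E$ is written $|E|$.

\begin{theorem}
Let $R\ge1$, and let $I=(A,A+M]\subset(0,N]$ with $M\ge N^{1/2}$. Let $I_1,\dots,I_4\subset I$ be intervals at mutual distance at least $M/R$. Then for every $\alpha>0$,
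\begin{equation}\label{four}
\Big|\Big\{x\in\Omega:\ \min_{1\le j\le4}|S_{I_j}(x)|>\alpha\Big\}\Big|\ll_R N^4M^2\alpha^{-12}.
\end{equation}
\end{theorem}

The quantity $N^4M^2$ is the one that appears in \cite[(2.23)]{B}. What matters for \S2 is that its sum over $N/M$ intervals is $N^5M$, which decreases with $M$. Throughout this section constants may depend on $R$, and on nothing else.

We prepare for the proof with a change of variable and two lemmas. In terms of $\sqrt v$, the curve $\Phi$ is an affine image of
$$
\gamma(t)=(t,t^2,t^3,t^4).
$$
To use this on $I$, set
$$
\lambda=\frac NM\in[1,N^{\frac12}],\qquad
t(v)=\frac{\sqrt v-\sqrt A}{\sqrt{A+M}-\sqrt A}\in[0,1]\quad(v\in I).
$$
Solving for $v$ gives
\begin{equation}\label{quad}
v=A+p\,t(v)+q\,t(v)^2,\qquad\text{where } p,q\ge0 \text{ and } p+q=M.
\end{equation}
In particular
\begin{equation}\label{lip}
|v-v'|\le2M\,|t(v)-t(v')|,
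\end{equation}
so the intervals $\tau_j=t(I_j)$ are at mutual distance at least $1/(2R)$.

If $s=\sqrt{v/N}$, then $\Phi(v)=(Ns^2,N^2s^4,N^2s^3,Ns)$ and $t(v)=\beta\,(s-\sqrt{A/N})$, where
$\beta=\sqrt N(\sqrt{A+M}+\sqrt A)/M\le2\lambda$.
Each coordinate of $\gamma(t(v))$ is thus a polynomial in $s$ of degree at most $4$, with coefficients $O(\lambda^4)$. Hence
\begin{equation}\label{affine}
\gamma(t(v))=\gamma_0+T\Phi(v)
\end{equation}
for a constant vector $\gamma_0$ and a real $4\times4$ matrix $T$ whose last two columns satisfy
\begin{equation}\label{cols}
|T_{k3}|\ll\frac{\lambda^4}{N^2}\le\frac\lambda M,\qquad
|T_{k4}|\ll\frac{\lambda^4}{N}=\frac{\lambda^3}M\qquad(1\le k\le4).
\end{equation}
The first of these bounds uses $\lambda^2\le N$.

The first lemma says that an approximate relation between points of $\gamma$ holds on each arc separately.

\begin{lemma}
Let $t_1,\dots,t_4,t_1',\dots,t_4'\in\tau_1\cup\dots\cup\tau_4$ satisfy
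$\big|\sum_i\gamma(t_i)-\sum_i\gamma(t_i')\big|\le\delta$. Then for each $j$,
\begin{equation}\label{cluster}
\Big|\sum_{i:\,t_i\in\tau_j}\gamma(t_i)-\sum_{i:\,t_i'\in\tau_j}\gamma(t_i')\Big|\ll\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $P(u)=\prod_i(u-t_i)$ and $Q(u)=\prod_i(u-t_i')$. By Newton's identities, the coefficients of $P$ are fixed polynomials in the bounded vector $\sum_i\gamma(t_i)$, and likewise for $Q$. So the coefficients of $P-Q$ are $O(\delta)$. On the contour $\{u\in\mathbb C:\operatorname{dist}(u,\tau_j)=1/(4R)\}$ we have $|P|,|Q|\ge(4R)^{-4}$, and therefore $P'/P-Q'/Q=O(\delta)$. The vector in \eqref{cluster} equals
$$
\frac1{2\pi i}\oint\gamma(u)\Big(\frac{P'(u)}{P(u)}-\frac{Q'(u)}{Q(u)}\Big)du ,
$$
taken over this contour, and so is $O(\delta)$.
\end{proof}

The second lemma is the arithmetic input. It is an elementary counterpart of Bourgain's observation that on two separated arcs the problem factors into two quadratic ones.

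\begin{lemma}
There is a constant $c>0$ with the following property. Let $i\ne j$, and let $n_1,\dots,n_4\in I_i$ and $m_1,\dots,m_4\in I_j$ be integers with $n_1\ne n_2$ and $m_1\ne m_2$. Suppose that
$$
\xi=\big[\Phi(n_1)-\Phi(n_2)+\Phi(m_1)-\Phi(m_2)\big]-\big[\Phi(n_3)-\Phi(n_4)+\Phi(m_3)-\Phi(m_4)\big]
$$
satisfies
\begin{equation}\label{close}
\xi_1=\xi_2=0,\qquad|\xi_3|\le c\lambda^{-1},\qquad|\xi_4|\le c\lambda^{-3}.
\end{equation}
Then $(n_1,n_2,m_1,m_2)=(n_3,n_4,m_3,m_4)$.
\end{lemma}

\begin{proof}
By \eqref{cols} and \eqref{close}, $|T\xi|\ll c/M$. In view of \eqref{affine}, Lemma A applies with $\delta\ll c/M$ to the images under $t$ of $(n_1,n_4,m_1,m_4)$ and $(n_2,n_3,m_2,m_3)$. It gives
$$
t(n_1)^k-t(n_2)^k-t(n_3)^k+t(n_4)^k=O(c/M)\qquad(k=1,2).
$$
By \eqref{quad}, the integer $n_1-n_2-n_3+n_4$ is $O(c)$, so it vanishes if $c$ is small. Since $\xi_1=0$, the same is true for the $m$'s. We may therefore write
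$$
(n_2,n_3,n_4)=(n_1+h,\ n_1+h',\ n_1+h+h'),\qquad
(m_2,m_3,m_4)=(m_1+l,\ m_1+l',\ m_1+l+l'),
$$
with $h,l\ne0$. For any real $\phi\in C^2(I_i)$, the mean value theorem gives
$$
\phi(n_1)-\phi(n_2)-\phi(n_3)+\phi(n_4)=hh'\phi''(v)\quad\text{for some }v\in I_i,
$$
and similarly on $I_j$. Thus $\xi_2=0$ means that $ll'=-hh'$. Consequently, for some $v\in I_i$ and $v'\in I_j$,
$$
|\xi_3|=\frac34N^{\frac12}\,|hh'|\,\Big|\frac1{\sqrt v}-\frac1{\sqrt{v'}}\Big|
\ge\frac{3\,|hh'|\,|v-v'|}{8N}\ge\frac{3\,|hh'|}{8R\lambda}.
$$
If $c<3/(8R)$, this forces $hh'=ll'=0$. Hence $h'=l'=0$.
\end{proof}

\noindent{\bf Proof of Theorem 1.}
Let $U$ be the set in \eqref{four}, and put
\begin{equation}\label{K}
K=\frac{\alpha^2}{C_0M},
\end{equation}
where $C_0\ge4$ is a constant to be chosen. Since $I$ contains at most $2M$ integers, $U$ is empty if $\alpha>2M$. If $K<1$, then \eqref{four} follows from $|U|\le4$. So we may assume that $1\le K\le M$.

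Fix a Schwartz function $\eta$ on $\R^4$ such that $|\eta|\ge1$ on the unit ball and $\widehat\eta$ is supported in the unit ball. (Take $\widehat\eta\ge0$ smooth, of integral $2$, and supported in the ball of radius $\frac16$.) For fixed $x\in\T^2\times\R^2$, define functions of $z\in\R^4$ by
$$
F_j(z)=\eta\Big(\frac zK\Big)\sum_{n\in I_j}a_n\,e\big(x\cdot\Phi(n)+z\cdot\gamma(t(n))\big),
\qquad\text{and let}\qquad g_j(x)=K^{-4}\|F_j\|_2^2 .
$$
Writing $T^*$ for the transpose of $T$, we have by \eqref{affine}
\begin{equation}\label{FS}
|F_j(z)|\ge|S_{I_j}(x+T^*z)|\qquad(|z|\le K).
\end{equation}

\medskip\noindent{\it Two local estimates.}
The function $\widehat{F_j}$ is supported in the $\frac1K$-neighbourhood $\Gamma_j$ of the arc $\gamma(\tau_j)$, and $|\Gamma_j|\ll K^{-3}$. By Cauchy--Schwarz and Plancherel,
\begin{equation}\label{sup}
\|F_j\|_\infty^2\le\|\widehat{F_j}\|_1^2\le|\Gamma_j|\,\|F_j\|_2^2\ll Kg_j(x).
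\end{equation}
Next, suppose that $\omega_1+\dots+\omega_4=\omega_1'+\dots+\omega_4'$ with $\omega_j,\omega_j'\in\Gamma_j$. Lemma A with $\delta=8/K$ shows that $|\omega_j-\omega_j'|\ll1/K$ for each $j$. So prescribing the sum confines $(\omega_1,\omega_2,\omega_3)$ to a ball of radius $O(1/K)$ in $\R^{12}$, and $1_{\Gamma_1}*\dots*1_{\Gamma_4}\ll K^{-12}$ everywhere. By Cauchy--Schwarz,
$$
|\widehat{F_1}*\dots*\widehat{F_4}|^2\ll K^{-12}\,|\widehat{F_1}|^2*\dots*|\widehat{F_4}|^2 .
$$
Integrating and using Plancherel, we obtain the standard four-linear inequality (compare \cite[(1.10)]{B})
\begin{equation}\label{rest}
\int_{\R^4}|F_1F_2F_3F_4|^2\,dz\ll K^4\prod_{j=1}^4g_j(x).
\end{equation}

\medskip\noindent{\it Removing the diagonal.}
Expanding the square gives
$$
g_j(x)=\sum_{n,n'\in I_j}a_n\overline{a_{n'}}\,e\big(x\cdot(\Phi(n)-\Phi(n'))\big)
\int_{\R^4}|\eta(z)|^2\,e\big(Kz\cdot(\gamma(t(n))-\gamma(t(n')))\big)\,dz .
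$$
The terms with $n=n'$ contribute at most $2M\|\eta\|_2^2$. Let $G_j(x)$ be the sum of the other terms. The integral vanishes unless $|t(n)-t(n')|\le2/K$, in which case $|n-n'|\le4M/K$ by \eqref{lip}. Hence $G_j$ has $O(M^2/K)$ nonzero terms, with coefficients $O(1)$.

Let $E_x=\{z\in\R^4:|z|\le K,\ x+T^*z\in U\}$. We claim that for every $x$,
\begin{equation}\label{point}
\alpha^8|E_x|\ll K^4\prod_{j=1}^4|G_j(x)| .
\end{equation}
We may suppose that $E_x$ is not empty. On $E_x$ all four $|F_j|$ exceed $\alpha$, by \eqref{FS}. So \eqref{sup} gives $g_j(x)\gg\alpha^2/K=C_0M$, with an absolute implied constant. Choose $C_0$ so large that this implies $g_j(x)\ge4M\|\eta\|_2^2$. Then $g_j(x)\le2G_j(x)$ for each $j$, and \eqref{point} follows from \eqref{rest}.

Now let
$$
\widetilde\Omega=\T^2\times[-C_1\lambda,C_1\lambda]\times[-C_1\lambda^3,C_1\lambda^3].
$$
By \eqref{cols} and $K\le M$, we can fix a constant $C_1\ge1/c$ such that $\Omega-T^*z\subset\widetilde\Omega$ whenever $|z|\le K$. Fubini's theorem then gives $\int_{\widetilde\Omega}|E_x|\,dx=|U|\cdot|\{|z|\le K\}|\gg K^4|U|$. By \eqref{point},
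\begin{equation}\label{global}
\alpha^8|U|\ll\int_{\widetilde\Omega}|G_1G_2G_3G_4|\,dx\le\|G_1G_2\|_{L^2(\widetilde\Omega)}\,\|G_3G_4\|_{L^2(\widetilde\Omega)} .
\end{equation}

\medskip\noindent{\it Orthogonality.}
The function $\psi(y)=(\sin y/y)^2$ exceeds $\frac12$ on $[-1,1]$, and $\widehat\psi$ is supported in $[-1,1]$. For $i\ne j$ we have
$$
\int_{\widetilde\Omega}|G_iG_j|^2dx\le4\int_{\T^2\times\R^2}|G_iG_j|^2\,
\psi\Big(\frac{x_3}{C_1\lambda}\Big)\psi\Big(\frac{x_4}{C_1\lambda^3}\Big)dx .
$$
The product $G_iG_j$ is a sum of $O(M^4/K^2)$ exponentials with bounded coefficients. Their frequencies are $\Phi(n_1)-\Phi(n_2)+\Phi(m_1)-\Phi(m_2)$, with $n_1\ne n_2$ in $I_i$ and $m_1\ne m_2$ in $I_j$. When the square on the right is expanded, a pair of these exponentials contributes only if the difference $\xi$ of their frequencies satisfies \eqref{close}. By Lemma B this happens only when a term is paired with itself. The weight has integral $O(\lambda^4)$, so
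\begin{equation}\label{orth}
\int_{\widetilde\Omega}|G_iG_j|^2dx\ll\lambda^4M^4K^{-2}=N^4K^{-2}.
\end{equation}
From \eqref{global}, \eqref{orth} and \eqref{K} we conclude that $|U|\ll\alpha^{-8}N^4K^{-2}\ll N^4M^2\alpha^{-12}$.\qed

\section{The mean value theorem}

We keep the notation $S_I$ and $\Omega$, and write $S=S_{(0,N]}$. In this section all implied constants are absolute.

\begin{theorem}
For $N\ge2$, $|a_n|\le1$ and $\alpha>0$,
\begin{equation}\label{weak}
\big|\{x\in\Omega:|S(x)|>\alpha\}\big|\ll N^6\alpha^{-12}.
\end{equation}
Consequently
\begin{equation}\label{strong}
\int_\Omega\Big|\sum_{1\le n\le N}a_n\,e\big(nx_1+n^2x_2+N^{\frac12}n^{\frac32}x_3+N^{\frac12}n^{\frac12}x_4\big)\Big|^{12}dx\ll N^6\log N .
\end{equation}
\end{theorem}

\begin{proof}
Take $R=2\cdot12^{12}$. For $0<M\le N$, let $b(M)$ be the least number such that
$$
\big|\{x\in\Omega:|S_I(x)|>\alpha\}\big|\le b(M)\,N^4M^2\alpha^{-12}
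$$
for all $\alpha>0$ and all $I=(A,A+M]\subset(0,N]$.

Suppose first that $N^{1/2}/R\le M<N^{1/2}$. Then $I$ contains $O(M)$ integers. The equations $n_1+n_2=n_3+n_4$ and $n_1^2+n_2^2=n_3^2+n_4^2$ force $\{n_1,n_2\}=\{n_3,n_4\}$, so $\int_\Omega|S_I|^4\ll M^2$. Hence $\int_\Omega|S_I|^{12}\ll M^{10}\le N^4M^2$, and $b(M)\ll1$ in this range.

Now let $M\ge N^{1/2}$, and cut $I$ into $R$ half-open intervals $J$ of length $M/R$. If $|S_I(x)|>\alpha$, then either $|S_J(x)|>\alpha/12$ for some $J$, or $|S_J(x)|>\alpha/(2R)$ for at least seven $J$. Indeed, otherwise
$$
|S_I(x)|\le6\cdot\frac\alpha{12}+R\cdot\frac\alpha{2R}=\alpha .
$$
Of seven such intervals, the first, third, fifth and seventh are at mutual distance at least $M/R$. We use the definition of $b(M/R)$ for the first alternative. For the second we apply Theorem 1 to each of the at most $R^4$ separated quadruples. This gives
$$
\big|\{x\in\Omega:|S_I(x)|>\alpha\}\big|\le R\,b\Big(\frac MR\Big)N^4\Big(\frac MR\Big)^2\Big(\frac{12}\alpha\Big)^{12}+O(N^4M^2\alpha^{-12}).
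$$
By the choice of $R$,
\begin{equation}
b(M)\le\tfrac12\,b(M/R)+O(1)\qquad(N^{\frac12}\le M\le N).
\end{equation}
Applying this to $M=N,\,N/R,\,N/R^2,\dots$ until the first range is reached, we get $b(N)\ll1$. This is \eqref{weak}.

Finally, $|S|\le N$ and $|\Omega|=4$, so
$$
\int_\Omega|S|^{12}dx\le4N^6+\int_{\sqrt N}^N12\alpha^{11}\,\big|\{x\in\Omega:|S(x)|>\alpha\}\big|\,d\alpha\ll N^6\log N ,
$$
which proves \eqref{strong}.
\end{proof}

The case $a_n=1$ is \eqref{main}. Applications use the following form, which contains \cite[Corollary 3]{B}.

\begin{corollary}
For $N^{-2}\le\delta\le1$ and $N^{-1}\le\Delta\le1$,
\begin{equation}
A_6(N,\delta,\Delta):=\int_\Omega\Big|\sum_{1\le n\le N}e\Big(nx_1+n^2x_2+\frac{x_3}\delta\Big(\frac nN\Big)^{\frac32}+\frac{x_4}\Delta\Big(\frac nN\Big)^{\frac12}\Big)\Big|^{12}dx\ll\delta\Delta N^9\log N .
\end{equation}
\end{corollary}

\begin{proof}
Substitute $x_3=\delta N^2y_3$ and $x_4=\Delta Ny_4$. Then $|y_3|,|y_4|\le1$, so the integral is at most $\delta\Delta N^3A_6(N)$.
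\end{proof}

\section{Application to the zeta function}

The bounds for exponential sums in \cite[\S\S3--5]{B} depend on decoupling at one point only, namely inequality (3.10) there. What is needed is
\begin{equation}
A_6(H,\delta,H\delta)\ll\delta^2H^{10+\ve}\qquad(H^{-2}\le\delta\le H^{-1}),
\end{equation}
and this follows from Corollary 3 with $N=H$ and $\Delta=H\delta$. The rest of those sections combines the Bombieri--Iwaniec method with earlier results on the second spacing problem and on exponential sums. That part is unchanged, and we do not reproduce it. Thus Bourgain's estimate
\begin{equation}
\zeta\Big(\frac12+it\Big)\ll_\ve t^{\frac{13}{84}+\ve}\qquad(t\ge1)
\end{equation}
and his exponent pair $(\frac{13}{84}+\ve,\frac{55}{84}+\ve)$ \cite[Theorems 5 and 6]{B} can be obtained without decoupling.

\section{Further comments}

Inequality \eqref{weak} is best possible up to the constant. Indeed, if $a_n=1$, then $|S(x)|\gg N$ whenever $N|x_1|$, $N^2|x_2|$, $N^2|x_3|$ and $N|x_4|$ are all at most $\frac1{100}$, and this box has measure $\gg N^{-6}$. The same example gives $A_6(N)\gg N^6$. We do not know whether the logarithm in \eqref{main} can be removed.

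For the other moments there is no loss. Integrating \eqref{weak} against $\alpha^{2r-1}$, as at the end of the proof of Theorem 2, gives
\begin{equation}
A_r(N)\ll_rN^r\quad(0<r<6),\qquad A_r(N)\ll_rN^{2r-6}\quad(r>6).
\end{equation}
In particular $A_5(N)\ll N^5$, where \cite{H-K} has $N^{5+\ve}$. For the parabola, a weak $L^6$ inequality without loss, valid for arbitrary $\ell^2$ coefficients, was recently proved in \cite{D-F-G-G-L}.

Our argument is specific to exponential sums: Lemma B uses the integrality of $n$, and \eqref{orth} uses the bound on the coefficients. It bypasses the decoupling inequality \cite[Theorem 1]{B} for general functions, and does not reprove it.

\end{document}
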